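\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fa}{\mathfrak a}
\newcommand{\cK}{\mathcal K}
\newcommand{\te}{\otimes}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\bi}{\mathbf i}
\newcommand{\bj}{\mathbf j}
\newcommand{\bw}{\mathbf w}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\newenvironment{pf}{\noindent{\bf Proof: }}{\hfill$\Box$\medskip}

\title{Quantum $SL(N,\R)$ and other split real groups\\
as locally compact quantum groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct locally compact quantum groups deforming $SL(N,\R)$ and all
other simply laced split real semisimple groups, for $\hbar=\pi/(2n+3)$.
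Their Gauss coordinates are selfadjoint operators of both signs. In higher
rank only the totally positive semigroup had been quantized in this sense,
and only in the classical types. Our proof covers that semigroup too, in
all types.

\noindent{\bf keywords:} quantum group, crossed product, quantum exponential
function\\
{\bf MSC-class:} 46L67 (Primary), 20G42, 17B37 (Secondary).
\end{abstract}

\section{Introduction}

The standard $q$-deformations of compact and of complex semisimple Lie
groups are locally compact quantum groups in the sense of Kustermans and
Vaes \cite{KV}. For the other real forms existence is an old problem,
because the sums prescribed by the comultiplication are not selfadjoint.
In rank one it was solved for the normalizer of $SU(1,1)$ \cite{KK} and for
the ``ax+b'' group \cite{WZ}, which is the building block of quantum
$SL(2,\R)$.

In higher rank De Commer, Schrader, Shapiro and Voigt \cite{DSSV} (type $A$)
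and De Commer, Janssens and Malfait \cite{DJM} (types $A$ to $D$) quantized
the totally positive semigroup of a split group, building on work of Frenkel
and Ip \cite{FI,I1,I2}. There all coordinates are positive, so sums have a
canonical selfadjoint extension. The exceptional types are left open in
\cite{DJM}. To our knowledge no locally compact standard deformation has
been constructed for a split real simple group of rank greater than one,
such as $SL(3,\R)$, or for its Borel subgroup.

Our purpose is to construct one for every simply laced split real group,
and to quantize the totally positive semigroup in every type. The main
results are Theorem \ref{borel} (Borel subgroups) and Theorem \ref{main}
(the whole group). Two features of \cite{WZ} persist for the real groups:
$\hbar$ takes the values $\pi/(2n+3)$, and each coordinate is accompanied by
a reflection operator which selects the selfadjoint extensions. The word
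``deformation'' refers, as in \cite{WZ,DJM}, to the relations and
comultiplication of the generators. We do not study the limit $\hbar\to0$.

The method of Theorem \ref{rep} comes from Rowicka-Kudlicka's description \cite{R} of the
unitary representations of the quantum ``ax+b'' group. She regards the
function algebra as a crossed product and uses the dual action to split off
the torus. What remains of a representation is one quantum exponential
function. We work letter by letter along a reduced word.
Integration over a dual action reduces the invariance of the Haar weight to
rank one (Section 4). Splitting off the torus turns every representation of
the Borel subgroup into an ordered product of exponential functions
(Section 5). One such product glues two Borel subgroups into the whole group
(Section 6).

Section 3 supplies the two facts on which this rests. They are called
exchangeability and integrability in \cite{DJM}, where it is shown that in
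the positive case they lead to a quantum group. We extend the first to
operators of both signs. We prove the second for all reduced words,
including the types $F_4$ and $E_8$ singled out in \cite{DJM}. A related
irreducibility problem is the subject of \cite{Irr}, which we do not use.

\section{Notation}

Tensor products of algebras are von Neumann tensor products, homomorphisms
are normal and unital, and $\Sigma$ is the flip. We use leg numbering.
A {\em symmetry} is a selfadjoint unitary. For commuting symmetries put
$\epsilon(p,p')=\frac12(1+p+p'-pp')$. If $v$ anticommutes with $p$ and
commutes with $p'$, then
\begin{equation}\label{cz}
\epsilon(p,p')\,v\,\epsilon(p,p')=vp' .
\end{equation}

For selfadjoint $x,y$ we write $\{x,y\}=c$ if $e^{itx}ye^{-itx}=y+ct$ for
all real $t$. Real linear combinations of operators having pairwise brackets
are essentially selfadjoint, and we identify them with their closures.

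Take finitely many selfadjoint generators with prescribed brackets. Take
also finitely many symmetries which commute with them and which pairwise
commute or anticommute in a prescribed way. These relations describe
projective representations of a group $A=\R^a\times\Z_2^b$. The von Neumann
algebra of the regular one will be called a {\em Weyl algebra}. We use two
standard facts on twisted group algebras.

\begin{itemize}
\item[(W1)] The {\em dual action} of $\hat A$ adds constants to the
selfadjoint generators and changes the signs of the symmetries. If
$A_1\subset A$ is the product of a subspace and a finite subgroup, the fixed
point algebra of $A_1^\perp$ is the Weyl algebra of $A_1$. Integration over
$A_1^\perp$ is an operator valued weight $P$. For $A_1=0$ it is a normal
semifinite faithful trace $\Tr$, and in general $\Tr=\Tr\circ P$ up to
normalization.
\item[(W2)] A {\em substitution} sends the generators of one Weyl algebra to
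independent linear combinations, respectively products, of the generators of
another, and respects the relations. It extends to an embedding. A bijective
substitution preserves $\Tr$ up to a constant. If all brackets are reversed
instead of preserved, one gets an antihomomorphism.
\end{itemize}

A {\em triple} $X=(x,s,\beta)$ consists of a selfadjoint operator and two
symmetries commuting with it. We put
\[
[X]=se^x,\qquad X^{-1}=(-x,s,\beta),\qquad XX'=(x+x',ss',\beta\beta'),
\]
the product being used only when the right hand side is a triple. We write
$X\te X'=(X\te1)(1\te X')$ and apply homomorphisms entrywise. A {\em letter}
is a triple with $s\beta=-\beta s$. Then $([X],\beta)$ is an $M$-pair in the
terminology of \cite{R}.

Let $\fa$ be a Euclidean space spanned by a reduced root system, with simple
roots $\alpha_i$ and simple reflections $r_i$. The indices $i$ are called
{\em colours}. Put $\hbar_i=(\alpha_i,\alpha_i)$ and
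$\langle\mu,\alpha_i\rangle=2(\mu,\alpha_i)/\hbar_i$. The longest element
$w_0$ of the Weyl group has length $\ell$. We treat two cases together.

{\em Real case.} The root system is simply laced and
$\hbar_i=\hbar=\pi/(2n+3)$ for some $n=0,1,2,\dots$ We fix a lattice $L$
between the root lattice and the weight lattice. It is the character lattice
of a split semisimple group $G$. Its dual $L^*$ with respect to
$2(\cdot,\cdot)/\hbar$ lies between the same two lattices.

{\em Positive case.} The root system and the scale of the inner product are
arbitrary. All symmetries are to be omitted, so a triple is just its first
entry.

\section{Quantum Borel group on Hilbert space level}

Fix a colour, write $\hbar=\hbar_i$ and put $\theta=2\pi/\hbar$.
Woronowicz's function \cite{W1}
\[
V_\theta(z)=\exp\Big(\frac1{2\pi i}\int_0^\infty\log(1+a^{-\theta})
\frac{da}{a+e^{-z}}\Big)
\]
extends meromorphically and satisfies, with a constant $c$ of modulus one,
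\begin{equation}\label{fe}
V_\theta(z+\pi i)=(1+e^{\theta z})V_\theta(z-\pi i),\qquad
V_\theta(z)V_\theta(-z)=c\,e^{-iz^2/2\hbar}.
\end{equation}
In the positive case put $F=V_\theta$. In the real case define $F$ on
$\R\times\{\pm1\}^2$ by
\[
F(z,1,\beta)=V_\theta(z),\qquad
F(z,-1,\beta)=\big(1+i(-1)^n\beta e^{\pi z/\hbar}\big)V_\theta(z-\pi i).
\]
This is the quantum exponential function. It has modulus one and tends to
$1$ as $z\to-\infty$.

For letters $X=(x,s,\beta)$ and $Y=(y,s',\beta')$ we write $X\prec Y$ if
$\{y,x\}=\hbar$ and the symmetries of each letter commute with all entries of
the other. Then the entries of $YX^{-1}$ commute, and we define the letter
\[
X\boxplus Y=F(YX^{-1})^*\,X\,F(YX^{-1}).
\]
A chain $X_1\prec\dots\prec X_m$ means that $X_p\prec X_l$ for all $p<l$.
The following theorem collects the known results in rank one.

\begin{thm}\label{one}
Let $X\prec Y\prec Z$.
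\begin{itemize}
\item[(a)] $[X\boxplus Y]$ is a selfadjoint extension of $[X]+[Y]$.
\item[(b)] $(X\boxplus Y)\boxplus Z=X\boxplus(Y\boxplus Z)$.
\item[(c)] For every letter $D$ the function $f(X)=F(D\te X)^*$ satisfies
\begin{equation}\label{exp}
f(X\boxplus Y)=f(X)f(Y).
\end{equation}
\item[(d)] Let $B$ be the Weyl algebra generated by a letter $X$ and an
operator $h$ with $\{h,x\}=\hbar$. It has a comultiplication $\Delta_B$ for
which $e^{ith}$ is group-like and
$\Delta_B(X)=(X\te1)\boxplus((h,1,1)\te X)$. The weight
$\psi_B=\Tr(e^{Qx}\,\cdot)$ is right invariant, where $Q=1$ in the real case
and $Q=1+2\pi/\hbar$ in the positive case.
\end{itemize}
\end{thm}

For the real case see \cite{W1,WZ,R}, and \cite{VD,W2} for the weight. For
the positive case see \cite{W1,I1,DSSV}.

\begin{lem}\label{calc}
\begin{itemize}
\item[(i)] If $X\prec Y$, then $X\boxplus Y=F(XY^{-1})\,Y\,F(XY^{-1})^*$.
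\item[(ii)] If $X_1\prec\dots\prec X_m$ and $1\le k\le m$, then
$X_1\boxplus\dots\boxplus X_m=(U'U)^*X_kU'U$, where
\[
U=F(X_mX_k^{-1})\cdots F(X_{k+1}X_k^{-1}),\qquad
U'=F(X_1X_k^{-1})^*\cdots F(X_{k-1}X_k^{-1})^* .
\]
\item[(iii)] An antiisomorphism $R$ satisfies
$R(X\boxplus Y)=R(Y)\boxplus R(X)$.
\item[(iv)] Let the symmetries of a triple $K$ commute with each other and
with $X,Y$. Let its first entry commute with the symmetries of $X,Y$ and
have equal brackets with $x,y$. Then $K(X\boxplus Y)=KX\boxplus KY$.
\end{itemize}
\end{lem}

\begin{pf}
We first show that
\begin{equation}\label{inv}
F(z,s,\beta)F(-z,s,\beta)=c\,e^{-iz^2/2\hbar}\,\epsilon(s,\beta).
\end{equation}
For $s=1$ this is (\ref{fe}). For $s=-1$ put $u=e^{\pi z/\hbar}$. The product
of the two prefactors is $i(-1)^n\beta(u+u^{-1})$. By (\ref{fe}),
\[
V_\theta(z-\pi i)V_\theta(-z-\pi i)
=\frac{c\,e^{-i(z-\pi i)^2/2\hbar}}{1+u^{-2}}
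=\frac{c\,e^{-iz^2/2\hbar}\,i^{2n+3}}{u+u^{-1}} .
\]
Since $(-1)^ni^{2n+4}=1$ and $\epsilon(-1,\beta)=\beta$, we obtain
(\ref{inv}).

Let $g$ be the right hand side of (\ref{inv}) evaluated at $YX^{-1}$. The
bracket $\{y-x,x\}=\hbar$ and (\ref{cz}) give $g^*Xg=Y$. As
$F(YX^{-1})=gF(XY^{-1})^*$, this proves (i).

The ratio of two neighbours in a chain commutes with all other members. By
associativity, the definition of $\boxplus$ and (i), one conjugation
therefore deletes either of the two neighbours from the sum. Deleting
$X_{k+1},\dots,X_m$ and then $X_{k-1},\dots,X_1$ gives (ii).

Part (iii) follows by applying $R$ to the definition and comparing with (i).
In (iv) we have $KX\prec KY$, the ratio is still $YX^{-1}$, and $K$ commutes
with it.
\end{pf}

We now attach an algebra to every word. There are two versions, because the
Borel subgroup is paired with its mirror image rather than with itself. In
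version $+$ we use the lattice $L$ and write $(u,v)=(s,\beta)$ for the
symmetries of a letter. In version $-$ we use $L^*$ and write
$(u,v)=(\beta,s)$. In the positive case the versions coincide. Until
Proposition \ref{pair} either version may be meant.

\begin{defi}
For a word $\bi=(i_1,\dots,i_m)$ let $M_\bi$ be the Weyl algebra generated by
letters $X_l=(x_l,s_l,\beta_l)$, operators $h(\xi)$ linear in $\xi\in\fa$,
and symmetries $\kappa_\mu$ multiplicative in the lattice element $\mu$. The
relations are
\begin{align*}
\{x_l,x_p\}&=(\alpha_{i_l},\alpha_{i_p}), &
u_lv_p&=(-1)^{\langle\alpha_{i_l},\alpha_{i_p}\rangle}v_pu_l\quad(p<l),\\
\{h(\xi),x_l\}&=(\xi,\alpha_{i_l}), &
\kappa_\mu v_l&=(-1)^{\langle\mu,\alpha_{i_l}\rangle}v_l\kappa_\mu,
\end{align*}
and $u_lv_l=-v_lu_l$. All other pairs of generators commute. The subalgebra
generated by the letters is $N_\bi$. The letters of colour $i$ form a chain,
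and $E_i$ is their $\boxplus$-sum. We put
$K_i=(h(\alpha_i),\kappa_{\alpha_i},1)$ in version $+$ and
$K_i=(h(\alpha_i),1,\kappa_{\alpha_i})$ in version $-$.
\end{defi}

Terms containing $E_i$ are omitted if $i$ does not occur in the word. The
letter $X_l$ has {\em degree} $\alpha_{i_l}$, and degrees add in products and
linear combinations.

On the usual invariant domain of Gaussians times polynomials, the operators
$[X_l]$ and $[K_i]$ commute up to powers of $q_i=e^{-i\hbar_i/2}$. There
$[E_i]=\sum_{i_l=i}[X_l]$ by Theorem \ref{one}(a). This is Feigin's
homomorphism \cite{Be}. So on this domain $[E_i]$ and $[K_i]$ satisfy the
defining relations of the quantum Borel algebra, including the Serre
relations.

An embedding $M_\bi\to M_\bj$ is {\em admissible} if it preserves all $E_i$,
$h(\xi)$ and $\kappa_\mu$.

\begin{prop}\label{moves}
\begin{itemize}
\item[(i)] If $\bj$ arises from $\bi$ by replacing one entry $j$ by $j,j$,
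there is an admissible embedding $M_\bi\to M_\bj$.
\item[(ii)] If $\bi$ and $\bj$ differ by a braid move, there is an admissible
isomorphism $M_\bj\to M_\bi$. It is a degree preserving substitution of
letters followed by conjugation with a unitary of $N_\bi$.
\end{itemize}
\end{prop}

\begin{pf}
For an expression in the letters of a segment of the word, the relations
with all generators outside the segment depend only on its degree.
Expressions of degree zero commute with these generators. By associativity
we may therefore work inside the segment concerned.

(i) Let $X',X''$ be the two new letters. Substitute $X'$ for the old letter
and conjugate with $F(X''X'^{-1})^*$. The old letter goes to
$X'\boxplus X''$.

(ii) A move $ij\leftrightarrow ji$ exchanges two commuting letters. For a
move $iji\leftrightarrow jij$ let $X,Y,Z$ be the letters of colours $i,j,i$.
Put
\[
X'=YZX^{-1},\qquad Y'=X,\qquad Z'=Y .
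\]
Their degrees are $\alpha_j,\alpha_i,\alpha_j$. From
$\{y,x\}=\{z,y\}=-\hbar/2$ and $\{z,x\}=\hbar$ we get the same brackets for
$x',y',z'$. Record by a vector in $\Z_2^3$ which of $v_X,v_Y,v_Z$
anticommute with a given symmetry. For $u_X,u_Y,u_Z$ these vectors are
\[
(1,0,0),\qquad(1,1,0),\qquad(0,1,1).
\]
For $u_Xu_Yu_Z,\ u_X,\ u_Y$ tested against $v_Xv_Yv_Z,\ v_X,\ v_Y$ we find
the same three vectors. Hence $X',Y',Z'$ define a bijective substitution.

Let $U=F(ZX^{-1})=F(X'Z'^{-1})$. The definition of $\boxplus$ and Lemma
\ref{calc}(i) give
\[
U^*Y'U=X\boxplus Z,\qquad U^*(X'\boxplus Z')U=Y .
\]
This settles all simply laced types, and in particular the real case.

In the positive case the moves of length $4$ and $6$ remain. Length $4$ is
treated directly in \cite{DJM}. Both follow from the quantization of cluster
varieties, which we use only here. The first $x_l$ of each colour (frozen)
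and the differences of successive $x_l$ of equal colour (mutable) are the
logarithmic coordinates of a quantum seed. We quote two results.
\begin{itemize}
\item The seeds of the two words are connected by mutations which identify
their Laurent polynomials $\sum_{i_l=i}e^{x_l}$. These polynomials remain
Laurent in every seed \cite{FG1,I2,GS}.
\item Mutation at a coordinate $z$ is implemented by a substitution adding
multiples of $z$, followed by conjugation with $F(\pm z)^{\pm1}$. These
transformations identify the Schwartz spaces of the seeds, which contain the
Gaussian domain. On them they intertwine all elements that are Laurent in
every seed \cite{FG2,GS}.
\end{itemize}
The conjugations of Lemma \ref{calc}(ii) with $k=1$ are mutations. They lead
to a seed in which $\sum_{i_l=i}e^{x_l}$ is a monomial. So this polynomial is
essentially selfadjoint on the Schwartz space, with closure $[E_i]$. This
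holds for both words, so the mutations identify their operators $E_i$.
Degrees are preserved because mutable coordinates have degree zero.
\end{pf}

The next theorem recovers the individual letters from their sums. The
inequalities in its proof define Lusztig's cone of tight monomials \cite{Lu}.

\begin{thm}\label{gen}
If $\bi$ is reduced, the entries of the triples $E_i$ generate $N_\bi$.
\end{thm}

\begin{pf}
For $\lambda\in\fa$ define numbers $c_l=c_l(\lambda)$ recursively by
\begin{equation}\label{rec}
c_l=\Big\langle\lambda-\sum_{p<l}c_p\alpha_{i_p},\ \alpha_{i_l}\Big\rangle,
\qquad\mbox{so that}\qquad
\lambda-\sum_{p\le l}c_p\alpha_{i_p}=r_{i_l}\cdots r_{i_1}\lambda .
\end{equation}
For successive positions $p<p'$ of the same colour $i$ put
\[
\Lambda_{p'}(a)=a_p+a_{p'}
+\sum_{p<l<p'}\langle\alpha_{i_l},\alpha_i\rangle a_l,\qquad a\in\R^m .
\]
Subtracting the recursions for $p$ and $p'$ gives $\Lambda_{p'}(c)=0$. If
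$\lambda$ is strictly dominant, all $c_l$ are positive, since $\bi$ is
reduced. The forms $\Lambda_{p'}$ are linearly independent, since their last
variables differ. Perturbing $c$, we find $a$ with all $a_l>0$ and all
$\Lambda_{p'}(a)<0$.

Let $N'\subset N_\bi$ be the algebra generated by the $E_i$, and let $e_i$ be
the first entry of $E_i$. For $t>0$ put $S_0=Z_0=1$ and
\[
S_k=e^{-ita_kx_k}S_{k-1},\qquad Z_k=e^{-ita_ke_{i_k}}Z_{k-1}\in N' .
\]
Then $S_k^*x_pS_k=x_p+t\delta_k(p)$, where
\[
\delta_k(p)=\sum_{l\le k}a_l\,{\rm sgn}(l-p)\,(\alpha_{i_l},\alpha_{i_p}).
\]
Let $p\ne k$ have colour $i=i_k$. If $p>k$, then
\[
\delta_{k-1}(p)-\delta_{k-1}(k)=0,\qquad
\delta_k(p)-\delta_k(k)=-a_k\hbar_i<0 .
\]
If $p<k$, then
\[
\delta_{k-1}(p)-\delta_{k-1}(k)+a_k\hbar_i=\delta_k(p)-\delta_k(k)
=\hbar_i\sum_{p<p'\le k,\ i_{p'}=i}\Lambda_{p'}(a)<0 .
\]

By Lemma \ref{calc}(ii), $E_{i_k}=\tilde U_k^*X_k\tilde U_k$ with
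$\tilde U_k=U_k'U_k$. Here $U_k$ contains the factors $F(X_pX_k^{-1})$ with
$p>k$, and $U_k'$ contains the adjoint factors with $p<k$. Since $F\to1$ at
$-\infty$, the relations above give strong limits
\[
S_{k-1}^*\tilde U_kS_{k-1}\to U_k,\qquad S_k^*\tilde U_kS_k\to1
\qquad(t\to\infty).
\]
Multiplication and inversion of unitaries are strongly continuous, and
\[
S_k^*Z_k=(S_k^*\tilde U_k^*S_k)\,(S_{k-1}^*\tilde U_kS_{k-1})\,
(S_{k-1}^*Z_{k-1}).
\]
By induction $S_k^*Z_k\to\Omega_k=U_k\cdots U_1$. Hence also
$O_k=S_{k-1}^*\tilde U_kZ_{k-1}\to\Omega_k$. Now
\[
Z_{k-1}^*E_{i_k}Z_{k-1}=O_k^*\,(x_k+t\delta_{k-1}(k),s_k,\beta_k)\,O_k .
\]
Thus $O_k^*X_kO_k$ is affiliated with $N'$, and so is its limit
$\Omega_k^*X_k\Omega_k$.

For $l>k$ the unitary $U_l$ is built from degree zero expressions in letters
after $X_k$, so it commutes with $X_k$. Therefore
$\Omega_k^*X_k\Omega_k=\Omega_m^*X_k\Omega_m$ for every $k$. We conclude that
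$N'\supset\Omega_m^*N_\bi\Omega_m=N_\bi$.
\end{pf}

\section{Quantum Borel group as a crossed product}

The unitaries $e^{ih(\xi)}\kappa_\mu$ are the characters of an abelian group
$T$, and $M_\emptyset=L^\infty(T)$. In version $+$ of the real case,
$T={\rm Hom}(L,\R^\times)$ is the full real torus of $G$. The algebra $M_\bi$
is the crossed product of $N_\bi$ by $\hat T$.

By Theorem \ref{gen} there is at most one admissible map $M_\bi\to M_\bj$
when $\bi$ is reduced. By Proposition \ref{moves}(ii) we may therefore
identify the algebras $M_\bw$ of all reduced words $\bw$ of $w_0$. We call
this algebra $M$. Classically it corresponds to the coordinates
\[
x_{i_1}(t_1)\cdots x_{i_\ell}(t_\ell)\,t,\qquad t_l\in\R^\times,\ t\in T,
\]
on a dense open subset of the real Borel subgroup.

For two words there is a substitution
$\iota_{\bi,\bj}:M_{\bi\bj}\to M_\bi\te M_\bj$. It sends a character $\chi$
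of $T$ to $\chi\te\chi$, a letter $X$ of the first word to $X\te1$, and a
letter $X$ of colour $j$ of the second word to $K_j\te X$. In particular
$\iota_{\bi,\emptyset}$ is the dual action of $T$, with fixed point algebra
$N_\bi$.

Every colour is the last entry of some reduced word of $w_0$. By Proposition
\ref{moves} we can thus insert any colour immediately after $\bw$. Repeating
this gives an admissible embedding $M\to M_{\bw\bj}$ for every word $\bj$.
Composing with $\iota_{\bw,\bj}$ and using Lemma \ref{calc}(iv), we obtain
$\Delta_\bj:M\to M\te M_\bj$ with
\begin{equation}\label{delta}
\Delta_\bj(\chi)=\chi\te\chi,\qquad
\Delta_\bj(E_i)=(E_i\te1)\boxplus(K_i\te E_i).
\end{equation}
Put $\Delta=\Delta_\bw$. We have
\begin{equation}\label{ass}
(\id\te\iota_{\bj,\bj'})\Delta_{\bj\bj'}=(\Delta_\bj\te\id)\Delta_{\bj'},
\qquad
(\Delta\te\id)\Delta_\bj=(\id\te\Delta_\bj)\Delta .
\end{equation}
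Indeed, both identities hold on $\chi$ and $E_i$ by associativity of
$\boxplus$, and Theorem \ref{gen} applies. In particular $\Delta$ is
coassociative. For the same reason, if $\bw$ ends in $j$, then
\begin{equation}\label{last}
\Delta_{(j)}(X_l)=X_l\te1\quad(l<\ell),\qquad
\Delta_{(j)}(X_\ell)=(X_\ell\te1)\boxplus(K_j\te X).
\end{equation}

We turn to the Haar weight. Let $Q_i$ be the number in Theorem \ref{one}(d)
for $\hbar_i$, and define $\lambda$ by $\langle\lambda,\alpha_i\rangle=Q_i$.
Then $w_0\lambda=-\lambda$. Put
\[
w=\sum_l c_l(\lambda)x_l,\qquad \psi=\Tr(e^w\,\cdot).
\]
By (\ref{rec}), $w$ has degree $2\lambda$ and $c_\ell(\lambda)=Q_{i_\ell}$.
For any combination $\sum d_lx_l$ of degree $2\lambda$,
\[
\Big\{\sum_l d_lx_l,\ x_p\Big\}
=\Big(2\lambda-2\sum_{l<p}d_l\alpha_{i_l}-d_p\alpha_{i_p},\
\alpha_{i_p}\Big).
\]
These brackets all vanish exactly when $d$ satisfies (\ref{rec}). So $w$ is
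the only combination of degree $2\lambda$ which is central in $N_\bw$. By
Proposition \ref{moves}(ii) and (W2), the weight $\psi$ does not depend on
$\bw$ up to a constant.

\begin{prop}\label{haar}
If $y\in M_+$ and $\psi(y)<\infty$, then
$(\psi\te\id)\Delta_\bj(y)=\psi(y)1$ for every nonempty word $\bj$.
\end{prop}

\begin{pf}
First let $\bj=(j)$ and choose $\bw$ ending in $j$. Let $B_1\subset M$ be
generated by $X_\ell$ and $K_j$. Its elements are $B$-valued functions on the
spectrum of $\kappa_{\alpha_j}$, which is a subgroup of $\{\pm1\}$. By
(\ref{last}), for $y\in B_1$,
\[
\Delta_{(j)}(y)(\varepsilon,\varepsilon')
=(\id\te\pi_\varepsilon)\Delta_B\big(y(\varepsilon\varepsilon')\big),
\]
where the automorphism $\pi_\varepsilon$ of $B$ multiplies $u$ by
$\varepsilon$. By Theorem \ref{one}(d) the weight
$\psi_1(y)=\sum_\varepsilon\psi_B(y(\varepsilon))$ is invariant under
$\Delta_{(j)}$.

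Let $\Xi$ be the group of dual automorphisms of $M$ which fix $B_1$. For
$\pi\in\Xi$, formulas (\ref{delta}) and (\ref{last}) show that
$(\pi\te\id)\Delta_{(j)}=\Delta_{(j)}\pi$. Integration over $\Xi$ gives
$(P\te\id)\Delta_{(j)}=\Delta_{(j)}P$. By monotone convergence the weight
$\psi_0=\psi_1\circ P$ is invariant. By (W1) it equals
$\Tr(e^{Q_jx_\ell}\,\cdot)$, after normalization.

The operator $w'=w-Q_jx_\ell$ is a combination of $x_1,\dots,x_{\ell-1}$, and
it commutes with $x_\ell$. Put $g_d=\min(d,e^{w'/2})$. Then
\[
\Delta_{(j)}(g_d)=g_d\te1,\qquad \psi(y)=\sup_d\psi_0(g_dyg_d).
\]
Hence $\psi$ is invariant under $\Delta_{(j)}$.

Next let $z\in(M\te M_{\bj'})_+$ be such that $(\psi\te\id)(z)$ is bounded.
We claim that
\[
(\psi\te\id\te\id)(\Delta_{(j)}\te\id)(z)=1\te(\psi\te\id)(z).
\]
By the case just proved and polarization, the two quadratic forms agree on
the algebraic tensor product of the Hilbert spaces. The left one is lower
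semicontinuous, so it is bounded everywhere, and the claim follows. Taking
$z=\Delta_{\bj'}(y)$ and using the first identity in (\ref{ass}), we conclude
by induction on the length of $\bj$.
\end{pf}

\begin{thm}\label{borel}
In the real case, and in the positive case of any type, $(M,\Delta)$ is a
locally compact quantum group with right Haar weight $\psi$. It is generated
by the $E_i$ and the characters of $T$. The operator $\Delta([E_i])$ is a
selfadjoint extension of
\[
[E_i]\te1+[K_i]\te[E_i].
\]
\end{thm}

\begin{pf}
By \cite{KV} and the preceding results, only a left invariant weight is
missing. Let $X'_l$ be the letters of the reversed word. The assignment
\[
X_l\mapsto K_{i_l}^{-1}X'_{\ell+1-l},\qquad h(\xi)\mapsto-h(\xi),\qquad
\kappa_\mu\mapsto\kappa_\mu
\]
reverses all brackets and preserves the relations between symmetries. By
(W2) it defines an antiautomorphism $R$ of $M$. Lemma \ref{calc}(iii),(iv)
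gives $R(E_i)=K_i^{-1}E_i$ and
\begin{align*}
(R\te R)\Delta(E_i)
&=(K_i^{-1}\te K_i^{-1}E_i)\boxplus(K_i^{-1}E_i\te1)\\
&=(K_i^{-1}\te K_i^{-1})\big((1\te E_i)\boxplus(E_i\te K_i)\big)
=\Sigma\Delta(R(E_i)).
\end{align*}
The same identity holds on the characters of $T$, hence on $M$ by Theorem
\ref{gen}. So $\psi\circ R$ is left invariant.
\end{pf}

\section{Representation theorem}

\begin{defi}
A unitary representation of $(M,\Delta)$ on a Hilbert space $\cK$ is a
unitary $V\in B(\cK)\te M$ with $(\id\te\Delta)V=V_{12}V_{13}$. An
exponential function of colour $j$ is a unitary $f(X)\in B(\cK)\te N_{(j)}$
satisfying (\ref{exp}).
\end{defi}

In the real case all exponential functions have the form $F(D\te X)^*$, with
$[D]$ now allowed to have a kernel \cite{W1,R}. So the next theorem extends
the formula of \cite{R} to higher rank.

\begin{thm}\label{rep}
The unitary representations of $(M,\Delta)$ on $\cK$ are exactly the
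operators
\begin{equation}\label{V}
V=f_{i_1}(X_1)\cdots f_{i_\ell}(X_\ell)\,C ,
\end{equation}
where $C\in B(\cK)\te L^\infty(T)$ is a unitary representation of $T$, the
$f_j$ are exponential functions with
\begin{equation}\label{cov}
C_{12}\,f_j(1\te X)\,C_{12}^*=f_j(K_j\te X),
\end{equation}
and the product (\ref{V}) is the same for all reduced words of $w_0$.
\end{thm}

\begin{pf}
Let $V$ be a representation and put $Z=V_{12}^*(\id\te\Delta_\bj)(V)$. The
second identity in (\ref{ass}) gives $(\id\te\Delta\te\id)Z=Z_{134}$. In a
locally compact quantum group only scalars satisfy $\Delta(y)=1\te y$. Hence
$Z=V^\bj_{13}$ for a unitary $V^\bj\in B(\cK)\te M_\bj$, and $V^\bw=V$. The
first identity in (\ref{ass}) gives
\begin{equation}\label{mult}
(\id\te\iota_{\bj,\bj'})V^{\bj\bj'}=V^\bj_{12}V^{\bj'}_{13}.
\end{equation}

For two empty words this says that $C=V^\emptyset$ represents $T$. For the
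words $(j),\emptyset$ it says that $f_j=V^{(j)}C^*$ is fixed by the dual
action, so $f_j\in B(\cK)\te N_{(j)}$. For $\emptyset,(j)$ it is (\ref{cov}).
By induction on the length of $\bj$,
\begin{equation}\label{Vj}
V^\bj=f_{j_1}(X_1)\cdots f_{j_m}(X_m)\,C .
\end{equation}
An admissible map $M_\bj\to M_{\bj'}$ carries $\Delta_\bj$ to
$\Delta_{\bj'}$, hence $V^\bj$ to $V^{\bj'}$. Applied to
$M_{(j)}\to M_{(j,j)}$, this gives (\ref{exp}) for $f_j$.

Conversely, let $C$ and $f_j$ be as in the statement and define $V^\bj$ by
(\ref{Vj}). Then (\ref{cov}) implies (\ref{mult}). Write $V$ in a word ending
in $j$. By (\ref{last}), (\ref{exp}) and (\ref{cov}),
\[
(\id\te\Delta_{(j)})V=V_{12}V^{(j)}_{13}.
\]
By (\ref{ass}) and (\ref{mult}) the same holds for all nonempty words, in
particular for $\bw$.
\end{pf}

We now use both versions. Denote them by $M^-$ and $M^+$, with letters $Y_p$
and $X_l$. Let $(\xi_a)$ be an orthonormal basis of $\fa$, and let
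$(\mu_a^*)$ and $(\mu_a)$ be dual bases of $L^*$ and $L$. In $M^-\te M^+$ put
\begin{align*}
C&=\exp\Big(i\sum_ah(\xi_a)\te h(\xi_a)\Big)
\prod_a\epsilon(\kappa_{\mu_a^*}\te1,\,1\te\kappa_{\mu_a}),\\
\Theta&=F(E_{i_1}\te X_1)^*\cdots F(E_{i_\ell}\te X_\ell)^*,
\qquad W=\Theta C .
\end{align*}
The formal counterpart of $W$ is the universal $R$-matrix. The two
factorizations of $\Theta$ used below are known in that setting
\cite{Be,I2}.

\begin{prop}\label{pair}
We have $(\id\te\Delta)W=W_{12}W_{13}$ and $(\Delta\te\id)W=W_{13}W_{23}$.
\end{prop}

\begin{pf}
Choose any reduced words $\bj$ for $M^-$ and $\bi$ for $M^+$. By Theorem
\ref{one}(c), $\Theta$ is the product of the factors $F(Y_p\te X_l)^*$ over
all pairs with $j_p=i_l$, ordered first by $l$ and then by $p$.

Consider two such pairs with $l<l'$ and $p>p'$. The bracket of the first
entries of $Y_p\te X_l$ and $Y_{p'}\te X_{l'}$ is
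$(\alpha_{i_l},\alpha_{i_{l'}})-(\alpha_{i_l},\alpha_{i_{l'}})=0$. The
symmetries $s_p\te s_l$ and $\beta_{p'}\te\beta_{l'}$ commute in each leg.
The symmetries $\beta_p\te\beta_l$ and $s_{p'}\te s_{l'}$ commute in each leg
up to the same sign. Here we use that $s$ and $\beta$ have opposite roles in
the two versions. So the two factors commute.

We may therefore order the product first by $p$ and then by $l$. This gives
\[
\Theta=F(Y_1\te E_{j_1})^*\cdots F(Y_\ell\te E_{j_\ell})^* .
\]
Comparing the two expressions, we see that $\Theta$ depends on neither word.

The unitary $C$ is a bicharacter of the two tori. By (\ref{cz}) and the
defining relations,
\begin{equation}\label{C}
C(Y\te1)C^*=Y\te K_j,\qquad C(1\te X)C^*=K_j\te X
\end{equation}
for letters of colour $j$, and hence also for $E_j$. Thus
$f_j(X)=F(E_j\te X)^*$ satisfies (\ref{cov}), and Theorem \ref{rep} for $M^+$
gives the first identity. Theorem \ref{rep} for $M^-$, applied to the second
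expression for $\Theta$, gives the other.
\end{pf}

\section{Existence theorem}

We need two results of Baaj and Vaes \cite{BV}.

\begin{itemize}
\item[(B1)] Let $(M_1,\Delta_1)$ and $(M_2,\Delta_2)$ be locally compact
quantum groups. Let $Z\in M_1\te M_2$ be a unitary with
$(\Delta_1\te\id)Z=Z_{23}Z_{13}$ and $(\id\te\Delta_2)Z=Z_{13}Z_{12}$. Then
$M_1\te M_2$ is a locally compact quantum group with comultiplication
$(\id\te\Sigma\,{\rm Ad}Z\te\id)(\Sigma\Delta_1\te\Delta_2)$.
\item[(B2)] Let $N$ be a von Neumann subalgebra of a locally compact quantum
group. If $\Delta(N)\subset N\te N$ and $N$ is preserved by the scaling group
and the unitary antipode, then $N$ is a locally compact quantum group.
\end{itemize}

By Proposition \ref{pair}, (B1) applies to $Z=W^*$. So $M^-\te M^+$ is a
locally compact quantum group with
\[
\Delta_G=(\id\te\Sigma\gamma\te\id)(\Sigma\Delta\te\Delta),\qquad
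\gamma(y)=W^*yW .
\]
It has one copy of $\fa$ too many. Let $M_G\subset M^-\te M^+$ be generated
by
\[
K_{i_l}^{-1}Y_l\te1,\qquad h(\xi)\te1+1\te h(\xi),\qquad
1\te K_{i_l}^{-1}X_l
\]
and the symmetries $\kappa$ of both legs. This Weyl algebra has
$2\ell+\dim\fa=\dim G$ selfadjoint generators. They are the logarithms of the
moduli of the Gauss coordinates. In the real case there are also $\dim G$
signs and $\dim G$ reflection operators.

\begin{thm}\label{main}
We have $\Delta_G(M_G)\subset M_G\te M_G$, and $(M_G,\Delta_G)$ is a locally
compact quantum group. This holds for every simply laced split real
semisimple group and every $\hbar=\pi/(2n+3)$. In the positive case it holds
for every root system and every scale.
\end{thm}

\begin{pf}
For $\xi\in\fa$ let ${\sf c}_\xi={\rm Ad}\,e^{ih(\xi)}$. It adds
$(\xi,\alpha_{i_l})$ to $x_l$. Let ${\sf l}_\xi$ be the dual automorphism
which does the same and also adds $(\xi,\eta)$ to each $h(\eta)$. By (W1),
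$M_G$ is the fixed point algebra of the automorphisms
$\vartheta_\xi={\sf l}_{-\xi}\te{\sf l}_\xi$.

On the generators in (\ref{delta}) we see that
\[
\Delta{\sf l}_\xi=({\sf l}_\xi\te\id)\Delta
=({\sf c}_\xi\te{\sf l}_\xi)\Delta .
\]
From the definition of $W$,
\[
(\id\te{\sf l}_\xi)W=(e^{ih(\xi)}\te1)W,\qquad
({\sf l}_\xi\te\id)W=(1\te e^{ih(\xi)})W .
\]
Hence $(\id\te{\sf l}_\xi)\gamma=\gamma({\sf c}_{-\xi}\te{\sf l}_\xi)$ and
$({\sf l}_{-\xi}\te\id)\gamma=\gamma({\sf l}_{-\xi}\te{\sf c}_\xi)$.
Combining these identities, we obtain for $\vartheta=\vartheta_\xi$
\begin{equation}\label{cent}
\Delta_G\vartheta=(\vartheta\te\id)\Delta_G=(\id\te\vartheta)\Delta_G .
\end{equation}
This gives $\Delta_G(M_G)\subset M_G\te M_G$.

Let $\varphi,\sigma,\tau,S$ be the left Haar weight of $M^-\te M^+$, its
modular group, the scaling group and the antipode. Applying $\id\te\varphi$
to the first equality in (\ref{cent}) shows that $\varphi\vartheta=\varphi$.
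So $\vartheta$ commutes with $\sigma_t$. Since
$\Delta_G\sigma_t=(\tau_t\te\sigma_t)\Delta_G$, it commutes with $\tau_t$
too.

The antipode has a core spanned by the elements
$y=(\id\te\varphi)(\Delta_G(a^*)(1\te b))$ with $a,b$ square integrable, and
$Sy=(\id\te\varphi)((1\te a^*)\Delta_G(b))$ \cite{KV}. By (\ref{cent}),
\[
S\vartheta y=(\id\te\varphi)\big((1\te\vartheta(a^*))\Delta_G(b)\big)
=\vartheta^{-1}Sy .
\]
Therefore the unitary antipode conjugates $\vartheta_\xi$ into
$\vartheta_{-\xi}$. It preserves $M_G$, as does $\tau_t$, and (B2) applies.
\end{pf}

We finish by showing how matrix multiplication appears for $G=SL(N,\R)$. Let
$\omega$ be the first fundamental weight. Choose a reduced word consisting of
a word in $2,\dots,N-1$ followed by $1,2,\dots,N-1$. Denote its last $N-1$
letters by $Y^i$ and $X^i$. Put
\[
H=\big(h(\omega)\te1+1\te h(\omega),\ 1\te\kappa_\omega,\ 1\big).
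\]
In these Gauss coordinates the first row and the first column of the matrix
are monomials. They correspond to the selfadjoint operators
\[
g_{1k}=\Big[H\prod_{i<k}(1\te K_i^{-1}X^i)\Big],\qquad
g_{k1}=\Big[H\prod_{i<k}(K_i^{-1}Y^i\te1)\Big],
\]
which are affiliated with $M_G$ and have spectrum $\R$.

\begin{prop}
$\Delta_G(g_{11})$ is a selfadjoint extension of
$\sum_{k=1}^Ng_{1k}\te g_{k1}$.
\end{prop}

\begin{pf}
Put $A_i=Y^i\te X^i$ for $i\ge1$. The commutations in the proof of
Proposition \ref{pair} give
\[
\Theta^*=F(A_{N-1})\cdots F(A_1)\,\Theta' .
\]
The factors of $\Theta'$ have colours $2,\dots,N-1$, so they commute with
$g_{11}$.

Let $A_0$ be $H$ with its third entry replaced by the product of the third
entries of all $1\te X^i$. The first entries of $A_i$ and $A_{i+1}$ have
bracket $\hbar$, and those of nonadjacent triples commute. The second entry
of $A_i$ anticommutes with the third entry of $A_j$ exactly when $|i-j|=1$ or
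$i=j=0$. It follows that the triples $Z_i=A_0A_1\cdots A_i$ are letters, that
$Z_{N-1}\prec\dots\prec Z_0$, and that $A_i$ commutes with
$Z_0,\dots,Z_{i-2}$. By Lemma \ref{calc}(i) and induction,
\[
\Theta^*g_{11}\Theta=[Z_{N-1}\boxplus\dots\boxplus Z_0].
\]

To obtain $\Delta_G(g_{11})$ we conjugate with $C^*$, flip the two legs, and
multiply by the torus factors of $H$ in the two outer legs. By (\ref{C}),
$C^*A_iC=K_i^{-1}Y^i\te K_i^{-1}X^i$ for $i\ge1$. So these operations turn
$[Z_{k-1}]$ into $g_{1k}\te g_{k1}$. The statement follows from Lemma
\ref{calc}(iv) and Theorem \ref{one}(a).
\end{pf}

\end{document}
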